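# Euclidean distances and Gelfand numbers of convex hulls in Banach spaces of type $p$, and applications

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how far an $n$-dimensional subspace of a Banach space of type $p$ and cotype $q$, $1<p<2<q<\infty$, can be from Euclidean space. With $\gamma=1/p-1/q$, the largest possible Banach–Mazur distance has the exact order
$$n^{\gamma}\quad\text{if }\gamma<1/2,\qquad n^{1/2}(\log n)^{\gamma-1}\quad\text{if }\gamma\ge 1/2 .$$
Both orders are attained in superreflexive spaces. Hence the old question whether non-trivial type improves John's bound $n^{1/2}$ by a power of $n$ has a negative answer, even for uniformly convex spaces.

For $\gamma\ge1/2$ we also find the exact order of the Gelfand numbers of operators from $l_1^m$ into such spaces. As applications we obtain optimal estimates for Gelfand numbers of absolutely convex hulls and for eigenvalues of nuclear operators, and we exhibit badly complemented subspaces.

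## 1 Introduction

Let $X$ be a real Banach space with closed unit ball $B_X$ and dual $X'$. For a bounded set $A\subset X$, the *entropy number* $\varepsilon_n(A)$ is the infimum of all $\varepsilon$ such that $n$ balls of radius $\varepsilon$ cover $A$. We put $e_n(A):=\varepsilon_{2^{n-1}}(A)$. The *Gelfand numbers* of an operator $T$ are
$$c_n(T):=\inf\{\|T|_E\|:\operatorname{codim}E<n\}.$$
For the absolutely convex hull of $A$ one sets $c_n(\operatorname{aco}(A)):=c_n(T_A)$, where $T_A:l_1(A)\to X$ maps the unit vector with index $x$ to $x$.

Carl, Hinrichs and Rudolph [CHR12] studied how the entropy of $A$ controls that of $\operatorname{aco}(A)$ in spaces of type $p$. For Gelfand numbers they have the corresponding estimates only in Hilbert space, see [CHR12, Theorem 2.3 and Section 5.5]. The basic finite-dimensional estimates show the same difference. For $T:l_1^m\to X$ and $n\le m$, the Maurey–Carl inequality [Pi81, C85]
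$$e_n(T(B_{l_1^m}))\le c\,\Big(\frac{\log(2m/n)}{n}\Big)^{1/p'}\|T\|\tag{1.1}$$
holds in every space of type $p$. Its counterpart for Gelfand numbers, due to Carl and Pajor [CP88], concerns Hilbert space.

For a general space $X$ define
$$D_n(X):=\sup\{d(E,l_2^{\dim E}):E\subset X,\ \dim E\le n\},$$
where $d$ is the Banach–Mazur distance. The Carl–Pajor inequality then gives
$$c_n(T)\le c\,D_m(X)\Big(\frac{\log(2m/n)}{n}\Big)^{1/2}\|T\| .\tag{1.2}$$
John's theorem says that $D_n(X)\le n^{1/2}$. So (1.2) yields a polynomial gain as soon as the following question has a positive answer.

**Problem.** If $X$ has type $p>1$, is $D_n(X)\le c\,n^\beta$ for some $\beta<1/2$?

This is a well-known problem of the local theory, see [TJ89, §27]. Its condition also occurs as a hypothesis in work on strong property (T) [LMS16]. To our knowledge it has remained open, also for uniformly convex spaces. We show that the answer is negative and find the true order of growth. The results are stated in Section 2 and proved in Sections 3 and 4. Section 5 contains the applications.

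We fix some notation. With independent random signs $\epsilon_i$, the space $X$ has *type* $p$, respectively *cotype* $q$, if for all finite families
$$\Big(\mathbb E\Big\|\sum\epsilon_ix_i\Big\|^2\Big)^{1/2}\le \tau_p(X)\Big(\sum\|x_i\|^p\Big)^{1/p},\qquad\text{respectively}\qquad \Big(\sum\|x_i\|^q\Big)^{1/q}\le c\,\Big(\mathbb E\Big\|\sum\epsilon_ix_i\Big\|^2\Big)^{1/2}.$$
Conjugate exponents carry a prime, $\log$ is the binary logarithm, and $u_j$ are the unit vectors. The singular numbers of a matrix $M$ are $s_j(M)$, and $\|M\|_{S_r}$ is their $l_r$-norm. The letter $c$ denotes positive constants depending only on the exponents and on the space. We write $a_n\preccurlyeq b_n$ if $a_n/b_n$ is bounded, and $a_n\sim b_n$ if this holds in both directions.

## 2 Euclidean distances and Gelfand numbers in Banach spaces of type $p$

Throughout, $1<p<2<q<\infty$ and
$$\gamma:=\frac1p-\frac1q,\qquad \varrho(n):=\begin{cases}n^{\gamma-1/2},&\gamma<1/2,\\ (\log(n+1))^{\gamma-1},&\gamma\ge1/2.\end{cases}$$

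Milman and Wolfson [MW78] proved that $D_n(X)=o(n^{1/2})$ for spaces of non-trivial type. König, Retherford and Tomczak-Jaegermann [KRT80] showed that type $p$ and cotype $q$ imply $D_n(X)\preccurlyeq n^\gamma$. This settles the Problem if $\gamma<1/2$ and says nothing otherwise. The answer is also positive for the $\theta$-Hilbertian spaces studied in [Pi10]. From below, the spaces $l_p$ and $l_q$ give only the exponent $\max\{1/p-1/2,\,1/2-1/q\}$. Our main theorem closes this gap for all $p$ and $q$.

**Theorem 2.1.**

(i) *Every Banach space $X$ of type $p$ and cotype $q$ satisfies $D_n(X)\preccurlyeq n^{1/2}\varrho(n)$.*

(ii) *There is a separable superreflexive Banach space $Z=Z_{p,q}$ of type $p$ and cotype $q$ with $D_n(Z)\sim n^{1/2}\varrho(n)$.*

For $\gamma<1/2$, part (i) is the estimate of [KRT80], and part (ii) shows that it is sharp. For every $p<2$ we can choose $q$ with $\gamma=1/2$. After renorming, we obtain a uniformly convex space of type $p$ with
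$$D_n(Z)\sim\Big(\frac{n}{\log(n+1)}\Big)^{1/2}.$$

The same space is extremal for Gelfand numbers.

**Theorem 2.2.** *Let $X$ be of type $p$ and cotype $q$. Then for all $T:l_1^m\to X$ and $1\le n\le m$,*
$$c_n(T)\le c\,\Big(\frac{\log(2m/n)}{\log(2m)}\Big)^{1-\gamma}\|T\| .$$
*If $\gamma\ge1/2$, the result is optimal: whenever $n\le10^{-5}m$, there is a non-zero operator $T:l_1^m\to Z$ satisfying the reverse inequality with another constant.*

Thus, compared with (1.1), the denominator $n$ has to be replaced by $\log(2m)$.

The lower estimates come from a factorization theorem. For an $m\times m$ matrix $M$ and $k\le m$, let $\Delta_k(M)$ be the maximum of $|\langle Mb,y\rangle|$ over all $b,y\in[-1,1]^m$ with at most $k$ non-zero coordinates each. Put
$$\Lambda(M):=\max_{1\le k\le m}k^{-1-\gamma}\Delta_k(M).$$

**Theorem 2.3.** *There are a separable superreflexive space $Z$ of type $p$ and cotype $q$ and a constant $c_0=c_0(p,q)>0$ with the following property. For every non-zero square integer matrix $M$ there are $x_j\in B_Z$ and $y_i\in B_{Z'}$ with*
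$$\langle x_j,y_i\rangle=c_0\,M_{ij}/\Lambda(M).$$
*The functionals belonging to one matrix vanish on the vectors belonging to all other matrices.*

The space $Z$ is a twisted sum. The idea of twisting a direct sum by a nonlinear map that depends on the sizes of the coordinates goes back to [ELP75] and [KP79]. Our map discards the largest coordinates of the image under $M$.

The logarithmic upper estimates come from the next inequality, which uses type and cotype simultaneously.

**Theorem 2.4.** *Let $X$ be of type $p$ and cotype $q$, let $(\Omega,\mu)$ be a finite probability space, and let $x:\Omega\to B_X$. Let $K\ge8$, and let $h_1,\dots,h_N\in L_2(\mu)$ be pairwise orthogonal with $\|h_t\|_1\le1$ and $\|h_t\|_2^2\le K$. Then*
$$\frac1N\sum_{t=1}^N\Big\|\int h_t\,x\,d\mu\Big\|\le c\,\Big(\frac{\log K}{\log(N+1)}\Big)^{1-\gamma}.$$

Its proof combines Riesz products and Maurey's empirical method [Pi81] with the sampling scheme known as dependent random choice [FS11].

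## 3 Preliminary tools

We use the following known results.

**(A)** (Kwapień's criterion in dual form, see [Pi86, Chapter 2].) For finite-dimensional $E$, the distance $d(E,l_2^{\dim E})$ is the supremum of
$$\big\|\big(\sqrt{\nu_i\mu_j}\,\langle x_j,y_i\rangle\big)_{i,j}\big\|_{S_1}$$
over all finite families $x_j\in B_E$, $y_i\in B_{E'}$ and all probability vectors $\mu,\nu$.

**(B)** [KRT80] If $X$ has type $p$ and cotype $q$, then $D_n(X)\le c\,n^{1/p-1/q}$.

**(C)** [MP76, Pi82] If $X'$ has type $q'$, then $X$ has cotype $q$. If $X$ has type $p>1$ and cotype $q$, then $X'$ has type $q'$ and cotype $p'$.

**(D)** [ELP75, E72] If $Y\subset X$ and $X/Y$ are superreflexive, then so is $X$. A superreflexive space has an equivalent uniformly convex norm.

**(E)** [GG84] Let $\mu$ be the uniform probability on $m$ points and $1\le s\le m$. There is a subspace of $L_2(\mu)$ of codimension at most $s$ on which $\|h\|_2^2\le c\,\frac ms\log\big(\frac{2m}s\big)\|h\|_1^2$.

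The next lemma belongs to the three-space results of [ELP75] and [K81]. We include a proof.

**Lemma 3.1.** *If a closed subspace $Y\subset X$ has type $2$ and $X/Y$ has type $p<2$, then $X$ has type $p$.*

*Proof.* Fix $N$ and let $\tau<\infty$ be the type $p$ constant of $X$ for at most $N$ vectors. Choose $r\in\mathbb N$ with $3\tau_2(Y)(2/r)^{1/p-1/2}\le1/2$. Let $Q$ be the quotient map, and let $\ell$ be an odd, possibly nonlinear, right inverse of $Q$ with $\|\ell z\|\le2\|z\|$.

Suppose $\sum_{i\le N}\|x_i\|^p=1$. At most $r$ indices satisfy $\|x_i\|^p>1/r$. Divide the others into at most $r+1$ groups $g$ with $\theta_g:=\sum_{i\in g}\|x_i\|^p\le2/r$, and put $S_g=\sum_{i\in g}\epsilon_ix_i$.

The variables $S_g-\ell QS_g$ are independent, symmetric and $Y$-valued, and their norms are at most $3\|S_g\|$. Hence their sum has $L_2$-norm at most
$$3\tau_2(Y)\,\tau\Big(\sum_g\theta_g^{2/p}\Big)^{1/2}\le\tau/2 .$$
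Each $\ell QS_g$ has $L_2$-norm at most $2\tau_p(X/Y)$. Therefore $\tau\le r+\tau/2+2(r+1)\tau_p(X/Y)$, which bounds $\tau$ independently of $N$. ∎

**Lemma 3.2.** *For $m\ge16$ and $m^{-1/2}\le\theta\le1$ there is an $m\times m$ matrix $M$ with entries in $\{0,\pm1\}$ such that*
$$\|M\|_{S_2}^2\ge\theta m^2/2,\qquad\|M\|_{S_4}^4\le12\,\theta^2m^3,$$
$$\Lambda(M)\le c\begin{cases}m^{1/2-\gamma},&\gamma<1/2,\\ \big(\log(2m)/\log(2/\theta)\big)^{1-\gamma},&\gamma\ge1/2.\end{cases}$$
*For $\theta=1$ we may take all entries $\pm1$, and then*
$$\Lambda(M)\le c/\varrho(m),\qquad\|M\|_{S_1}\ge m^{3/2}/4,\qquad s_n(M)\ge\sqrt{m/2}\quad\text{for }n\le m/48.\tag{3.1}$$

*Proof.* Take independent entries equal to $1$ and $-1$ with probability $\theta/2$ each, and to $0$ otherwise. By Chebyshev's inequality, the first estimate fails with probability at most $1/16$. Since $\mathbb E\|M\|_{S_4}^4\le\theta m^2+2\theta^2m^3\le3\theta^2m^3$, the second fails with probability at most $1/4$.

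Put $v=\ln(e/\theta)$. An entry $\xi$ satisfies $\mathbb Ee^{\lambda\xi}\le e^{2\lambda^2/v}$. For $|\lambda|\ge v/2$ this follows from $|\xi|\le1$. For $|\lambda|\le v/2$ it follows from
$$\theta(\cosh\lambda-1)\le\tfrac12\lambda^2e^{1-v/2}\le\lambda^2/v.$$

Let $l_k=\ln(2em/k)$. By convexity, $\Delta_k(M)$ is the maximum of at most $e^{2kl_k}$ sums of $k^2$ independent copies of $\xi$. Each sum exceeds $5k^{3/2}(l_k/v)^{1/2}$ with probability at most $e^{-3kl_k}$. So, outside a set of probability $\sum_k(2e)^{-k}<1/4$,
$$\Delta_k(M)\le5k^{3/2}(l_k/v)^{1/2}\qquad\text{for all }k\le m.$$
For $\gamma<1/2$ this gives the bound for $\Lambda(M)$ directly. For $\gamma\ge1/2$, take the geometric mean of this estimate and of $\Delta_k(M)\le k^2$, with weights $2-2\gamma$ and $2\gamma-1$.

Let $\theta=1$. Then $\sum s_j^2=m^2$ and $\sum s_j^4\le12m^3$, so Hölder's inequality gives $\sum s_j\ge m^{3/2}/\sqrt{12}$. The $s_j\ge\sqrt{m/2}$ contribute at least $m^2/2$ to $\sum s_j^2$. By the Cauchy–Schwarz inequality there are at least $m/48$ of them. ∎

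## 4 Proof of the results

*Proof of Theorem 2.3.* We first treat one real $m\times m$ matrix with $\Lambda(M)=1$. Thus $\Delta_k(M)\le k^{1/p+1/q'}$.

**Step 1: two nonlinear maps.** Order the coordinates of $b\in\mathbb R^m$ by non-increasing modulus, breaking ties by the index. For $j\ge0$ let $b_j$ be the restriction of $b$ to the coordinates of rank $2^j,\dots,2^{j+1}-1$. Decompose $y=\sum_ly_l$ in the same way, and put
$$\beta_j=2^{j/p}\|b_j\|_\infty,\qquad\zeta_l=2^{l/q'}\|y_l\|_\infty .$$
By monotonicity, $\sum\beta_j^p\le2\|b\|_p^p$ and $\sum\zeta_l^{q'}\le2\|y\|_{q'}^{q'}$. Moreover,
$$\|b_j\|_1\le2^{j/p'}\beta_j,\qquad\|y_l\|_1\le2^{l/q}\zeta_l .$$

Write $Mb_j=H_j+R_j$, where $H_j$ keeps the $2^j$ coordinates of largest modulus and $R_j$ keeps the others. Likewise write $M^{\mathsf T}y_l=H_l^*+R_l^*$, where $H_l^*$ keeps the $2^l$ largest coordinates. Then $\|H_j\|_1\le\Delta_{2^j}(M)\|b_j\|_\infty$ and $\|R_j\|_\infty\le2^{-j}\|H_j\|_1$, and similarly for the transpose. This gives
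$$\|H_j\|_1\le2^{j/q'}\beta_j,\quad\|R_j\|_\infty\le2^{-j/q}\beta_j,\quad\|H_l^*\|_1\le2^{l/p}\zeta_l,\quad\|R_l^*\|_\infty\le2^{-l/p'}\zeta_l .$$
Define $\Phi(b)=\sum_jR_j$ and $\Psi(y)=\sum_lR_l^*$. Then $\|\Psi(y)\|_\infty\le c\|y\|_{q'}$. We claim that
$$|\langle Mb,y\rangle-\langle\Phi(b),y\rangle-\langle b,\Psi(y)\rangle|\le c\,\|b\|_p\|y\|_{q'} .\tag{4.1}$$

The expression inside the modulus is the sum over $j,l$ of
$$E_{jl}=\langle Mb_j,y_l\rangle-\langle R_j,y_l\rangle-\langle b_j,R_l^*\rangle .$$
For $j\le l$ we have
$$|E_{jl}|=|\langle H_j,y_l\rangle-\langle b_j,R_l^*\rangle|\le\big(2^{(j-l)/q'}+2^{(j-l)/p'}\big)\beta_j\zeta_l .$$
For $j>l$ we have
$$|E_{jl}|=|\langle b_j,H_l^*\rangle-\langle R_j,y_l\rangle|\le\big(2^{(l-j)/p}+2^{(l-j)/q}\big)\beta_j\zeta_l .$$
Young's convolution inequality gives $\sum|E_{jl}|\le c\|\beta\|_2\|\zeta\|_2$. Since $p,q'<2$, this proves (4.1).

**Step 2: the norm.** Let $Z_M$ be $\mathbb R^m\times\mathbb R^m$ with the norm
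$$\|(b,a)\|=\max\Big\{\|b\|_p,\ \sup_{\|y\|_{q'}\le1}|\langle a,y\rangle+\langle b,\Psi(y)\rangle|\Big\}.$$
The subspace $\{(0,a)\}$ is isometric to $l_q^m$. It is the kernel of the contraction $(b,a)\mapsto b$ onto $l_p^m$. By (4.1), every $b$ has the preimage $(b,\Phi(b)-Mb)$ of norm at most $c\|b\|_p$.

The vectors $(u_j,0)$ have norm at most $c$, by the bound for $\|\Psi(y)\|_\infty$. Next, $\Psi(u_i)$ differs from $M^{\mathsf T}u_i$ in at most one coordinate, and by at most $1$. Hence the functional
$$(b,a)\mapsto\langle a+Mb,u_i\rangle$$
has norm at most $2$. Its value at $(u_j,0)$ is $M_{ij}$.

**Step 3: the space.** Let $Z$ be the $l_2$-sum of the spaces $Z_{M/\Lambda(M)}$ over all non-zero square integer matrices $M$. After normalization, Step 2 provides the required vectors and functionals.

It also shows that $Z$ contains an $l_2$-sum $Y$ of spaces $l_q^m$ such that $Z/Y$ is isomorphic to an $l_2$-sum of spaces $l_p^m$. So $Z$ is superreflexive by (D) and has type $p$ by Lemma 3.1. The subspace $Y^\perp=(Z/Y)'$ of $Z'$ has type $2$, and the quotient $Z'/Y^\perp=Y'$ has type $q'<2$. By Lemma 3.1, $Z'$ has type $q'$. By (C), $Z$ has cotype $q$. ∎

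*Proof of Theorem 2.4.* Denote the left-hand side by $\delta$, so that $\delta\le1$. Put $k=\lfloor\log N/(24\log K)\rfloor$. The case $k=0$ is trivial, and for $k\ge1$ it suffices to show $\delta\le c\,k^{\gamma-1}$. Write
$$a=K^k,\qquad L=a^6,\qquad\text{so that}\quad 8^k\le a\quad\text{and}\quad N\ge a^{24}.$$
Choose $y_t\in B_{X'}$ norming $\int h_tx\,d\mu$. The mean over $t\in\{1,\dots,N\}$ is denoted by $\operatorname{Av}_t$.

**Step 1: a probability space.** Put $w_t=\frac12(|h_t|+2-\|h_t\|_1)$ and $\psi_t=h_t/(2w_t)$. Then
$$w_t\ge\tfrac12,\qquad\int w_t\,d\mu=1,\qquad\int w_t^2\,d\mu\le K,\qquad|\psi_t|\le1 .$$
For $\omega=(\omega_1,\dots,\omega_k)\in\Omega^k$ define
$$V(\omega)=\operatorname{Av}_t\prod_jw_t(\omega_j),\qquad\nu_\omega(t)=\frac1{NV(\omega)}\prod_jw_t(\omega_j).$$
Let $V_j$ be defined like $V$ with the $j$-th factor omitted. Then $V,V_j\ge2^{-k}$ and $V\ge V_j/2$.

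Choose $\omega$ at random with density $V$ with respect to $\mu^k$. Given $\omega$, choose $t_1,\dots,t_k$ independently with law $\nu_\omega$. Each pair $(t_i,\omega_j)$ then has density $w_t(\omega_j)$ with respect to the product of the uniform measure and $\mu$. Set
$$x_j=x(\omega_j),\qquad z_j=\int\psi_t(\omega_j)\,y_t\,d\nu_\omega(t),\qquad\chi_j=\int w_t(\omega_j)\,d\nu_\omega(t).$$
We obtain $\|z_j\|\le1$, $\chi_j\ge1/2$ and
$$\mathbb E\langle x_j,z_j\rangle=\delta/2,\qquad\mathbb E\chi_j\le K.\tag{4.2}$$

**Step 2: good points.** Consider the functions $\operatorname{Av}_t\prod_jf_{t,j}(\omega_j)$, where for each $j$ the family $(f_{t,j})_t$ is one of
$$(1),\qquad(w_t),\qquad(h_t),\qquad(w_t\min\{w_t,L\}).$$
We require that $(h_t)$ occurs at least once and the last family at most once. Let $G$ be the set of $\omega$ at which all these functions have modulus at most $1/a$.

There are at most $4^k\le a$ such functions. In each of them the $N$ summands are orthogonal in $L_2(\mu^k)$, so its squared norm is at most $L^2a/N$. Hence $\mu^k(G^c)\le L^2a^4/N$. Since $\|V\|_2\le a^{1/2}$, we get
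$$\mathbb P(G^c)\le a^9N^{-1/2}\le a^{-3}.\tag{4.3}$$

For $\sigma\in\{0,\pm1\}^k$ put $R_\sigma(t,\omega)=\prod_j(1+\sigma_j\psi_t(\omega_j))\ge0$. In the expansion of a product of factors $w_t(1+\sigma_j\psi_t)=w_t+\sigma_jh_t/2$, fewer than $2^k$ terms contain $h_t$. Also $2^k/a\le4^{-k}$. Therefore, for $\omega\in G$ and all $\sigma$ and $j$,
$$\Big|\int R_\sigma\,d\nu_\omega-1\Big|\le2^{-k},\tag{4.4}$$
$$\operatorname{Av}_t\prod_{j'\ne j}w_t(\omega_{j'})\big(1+\sigma_{j'}\psi_t(\omega_{j'})\big)\le2V_j(\omega),\tag{4.5}$$
$$\int\min\{w_t(\omega_j),L\}\,R_\sigma\,d\nu_\omega\le2(\chi_j+2^{-k})\le4\chi_j .\tag{4.6}$$
In (4.6), the $j$-th factor of $R_\sigma$ was first bounded by $2$.

**Step 3: splitting the indices.** Let $J_1(\omega)=\{j:\chi_j<K^2\}$, and for $2\le l\le k$ let
$$J_l(\omega)=\{j:K^l\le\chi_j<K^{l+1}\}.$$
By (4.2), $\mathbb P(j\in J_l)\le K^{1-l}$ and $\mathbb P(\chi_j\ge K^{k+1})\le1/a$. Together with (4.3) this yields
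$$\frac{k\delta}2\le2+\sum_{l=1}^k\mathbb E\Big[\mathbf 1_G\sum_{j\in J_l}\langle x_j,z_j\rangle\Big].\tag{4.7}$$

Fix $l$ and put $s=\lceil k/l\rceil$. Let $\epsilon_1,\dots,\epsilon_k,\eta_1,\dots,\eta_s$ be random signs, independent of each other and of $\omega$ and the $t_i$. Put $\sigma_j=\epsilon_j\mathbf 1_{J_l(\omega)}(j)$ and
$$\bar y(\omega,\epsilon)=\frac12\sum_{\eta=\pm1}\eta\int R_{\eta\sigma}(t,\omega)\,y_t\,d\nu_\omega(t).$$
For $j\in J_l$ we have $\mathbb E_\epsilon[\epsilon_j\bar y]=z_j$. Thus the $l$-th term of (4.7) equals $\mathbb E[\mathbf 1_G\langle\sum_{j\in J_l}\epsilon_jx_j,\bar y\rangle]$. Since $X$ has type $p$,
$$\mathbb E\Big\|\sum_{j\in J_l}\epsilon_jx_j\Big\|^2\le c\,\mathbb E|J_l|^{2/p}\le c\,k^{2/p}K^{1-l}.$$
We shall prove that
$$\mathbb E\big[\mathbf 1_G\|\bar y\|^2\big]\le c\,s^{-2/q}.\tag{4.8}$$
Then, by the Cauchy–Schwarz inequality, the $l$-th term is at most $c\,k^{\gamma}\,l^{1/q}K^{(1-l)/2}$. Summation over $l$ gives $\delta\le c\,k^{\gamma-1}$, as required.

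**Step 4: reduction of (4.8).** Put
$$F=\Big\|\frac1s\sum_{i\le s}\eta_iy_{t_i}\Big\|^2\in[0,1],\qquad\Pi=\prod_{i\le s}R_{\eta_i\sigma}(t_i,\omega).$$
Fix $\omega\in G$ and $\epsilon$. By (4.4), the measure $\frac12R_{\eta\sigma}(t,\omega)\nu_\omega(t)$ on pairs $(t,\eta)$ has mass $\kappa$ with $|\kappa-1|\le2^{-k}$. Apply Jensen's inequality to $s$ independent samples from the normalized measure. Since $s\le k$, we get
$$\|\bar y\|^2\le\kappa^{2-s}\,\mathbb E[F\Pi\mid\omega,\epsilon]\le2\,\mathbb E[F\Pi\mid\omega,\epsilon].$$
By (C), $X'$ has type $q'$, so $\mathbb EF\le c\,s^{-2/q}$. As $1/k\le s^{-2/q}$, it remains to show that
$$|\mathbb E[\mathbf 1_GF(\Pi-1)]|\le1/k .\tag{4.9}$$

Split $G$ into the sets $G_J=\{\omega\in G:J_l(\omega)=J\}$. On $G_J$, the product $\Pi$ consists of the factors $1+\eta_i\epsilon_j\psi_{t_i}(\omega_j)$ with $i\le s$ and $j\in J$. Expand $\Pi-1$ telescopically, one factor at a time, and condition on all signs. This produces at most $2^kk^2\le a$ terms, each of which is, up to sign, of the form
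$$I=\mathbb E\Big[\mathbf 1_{G_J}\,F\,\psi_{t_i}(\omega_j)\prod_{i'\le s}R_{\sigma^{i'}}(t_{i'},\omega)\Big].$$
Here $j\in J$, the vectors $\sigma^{i'}\in\{0,\pm1\}^k$ are fixed with $\sigma^i_j=0$, and $F$ depends only on $t_1,\dots,t_s$. Thus (4.9) follows from $|I|\le2a^{-3}$.

**Step 5: the estimate of $I$.** Let $P=\prod_{i'\ne i}w_{t_{i'}}(\omega_j)$, where $i'\le s$. We split $I$ according to whether $P>L$.

If $P>L$, then $\prod_{i'\ne i}\min\{w_{t_{i'}}(\omega_j),L\}\ge2^{-s}L$. The $t_{i'}$ are independent given $\omega$, and $\chi_j<K^{l+1}$ on $G_J$. By (4.4), (4.6) and $(l+1)(s-1)\le2k$, this part of $I$ has modulus at most
$$2^sL^{-1}\cdot2\,(4K^{l+1})^{s-1}\le a^3/L=a^{-3}.$$

For the other part, write $r_{i'j'}=w_{t_{i'}}(\omega_{j'})\big(1+\sigma^{i'}_{j'}\psi_{t_{i'}}(\omega_{j'})\big)$. Inserting the density of $(\omega,t_1,\dots,t_s)$, we find that this part equals
$$\frac12\operatorname{Av}_{t_1,\dots,t_s}\int h_{t_i}(\omega_j)\,F\,b\,f\,d\mu^k,$$
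where
$$b=\prod_{j'\ne j}r_{ij'},\qquad f=\mathbf 1_{G_J}\mathbf 1_{\{P\le L\}}\prod_{i'\ne i}\frac{\prod_{j'}r_{i'j'}}{V}.$$
The function $Fb$ does not depend on $\omega_j$, and $f$ does not depend on $t_i$.

Let $G'$ be the set where (4.5) holds for this $j$ and all $\sigma$. It contains $G$ and does not depend on $\omega_j$. From $r_{i'j}\le2w_{t_{i'}}(\omega_j)$ and $V\ge V_j/2$ we obtain
$$0\le f\le4^sL\,g,\qquad g:=\mathbf 1_{G'}\prod_{i'\ne i}\frac{\prod_{j'\ne j}r_{i'j'}}{V_j},$$
and $g$ depends neither on $\omega_j$ nor on $t_i$.

Now integrate over $\omega_j$ and $t_i$ first. Bessel's inequality gives
$$\operatorname{Av}_{t_i}\Big|\int h_{t_i}f\,d\mu(\omega_j)\Big|^2\le\frac KN\,(4^sLg)^2 .$$
By (4.5), the mean of $g$ over the remaining indices $t_{i'}$ is at most $2^s$. Finally,
$$\int(\operatorname{Av}_{t_i}b^2)^{1/2}\,d\mu^{k-1}\le(4K)^{k/2}\le a .$$
So this part of $I$ has modulus at most $(K/N)^{1/2}\,8^sL\,a\le a^9N^{-1/2}\le a^{-3}$. The proof is complete. ∎

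**Lemma 4.1.** *Let $X$ be of type $p$ and cotype $q$. Let $x_j\in B_X$ and $y_i\in B_{X'}$ be finite families, and let $\mu,\nu$ be probability vectors. Then the matrix $W=\big(\sqrt{\nu_i\mu_j}\langle x_j,y_i\rangle\big)$ satisfies*
$$s_n(W)\le c\,n^{-1/2}\varrho(n).$$

*Proof.* Define $S:L_2(\mu)\to X$ by $Sh=\sum_j\mu_jh(j)x_j$. We first show that $c_n(S)\le c\,\varrho(n)$. If $c_n(S)>\delta$, we can choose successively orthonormal $h_1,\dots,h_n$ with $\|Sh_t\|>\delta$. For $\gamma\ge1/2$, Theorem 2.4 with $K=8$ gives $\delta\le c\,\varrho(n)$.

For $\gamma<1/2$, choose $f_t\in B_{X'}$ norming $Sh_t$. By (C) and (B), their span is within distance $c\,n^{1/q'-1/p'}=c\,n^\gamma$ of a Euclidean space. So $\langle x_j,f_t\rangle=(\xi_j,\phi_t)$ for Hilbert space vectors with $\|\xi_j\|\le1$ and $\|\phi_t\|\le c\,n^\gamma$. By Bessel's inequality,
$$n\delta\le c\,n^\gamma\sum_t\Big\|\sum_j\mu_jh_t(j)\xi_j\Big\|\le c\,n^{\gamma+1/2},$$
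and again $\delta\le c\,\varrho(n)$.

The matrix $W$ represents the operator $h\mapsto(\langle Sh,y_i\rangle)_i$ from $L_2(\mu)$ to $L_2(\nu)$. Let $H$ be a subspace of codimension less than $n$ with $\|S|_H\|=c_n(S)$. Then
$$\|W|_H\|_{S_2}^2=\sum_i\nu_i\|y_i\circ S|_H\|^2\le c_n(S)^2 .$$
Hence $s_{2n-1}(W)\le n^{-1/2}c_n(S)$, and the assertion follows. ∎

*Proof of Theorem 2.1.* Let $E\subset X$ with $\dim E\le n$. The matrices in (A) have rank at most $n$, and the functionals extend to $X$ with the same norm. By Lemma 4.1,
$$d(E,l_2^{\dim E})\le c\sum_{j\le n}j^{-1/2}\varrho(j)\le c\,n^{1/2}\varrho(n).$$
This proves (i).

For (ii), let $Z$ be the space of Theorem 2.3. For $n\ge16$, apply that theorem to the $n\times n$ matrix $M$ of (3.1), and let $E$ be the span of the $x_j$. Using (A) with uniform weights, we get
$$d(E,l_2^{\dim E})\ge\frac{c_0\|M\|_{S_1}}{n\,\Lambda(M)}\ge c\,n^{1/2}\varrho(n).\qquad∎$$

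*Proof of Theorem 2.2.* Let $\|T\|\le1$. The upper estimate is trivial for $n\le2\sqrt m$. Otherwise put $s=\lfloor n/2\rfloor$, let $\mu$ be uniform on $\{1,\dots,m\}$, and let $x(j)=Tu_j$.

Suppose that $c_n(T)>\delta$. In the subspace given by (E) we can choose successively orthogonal $h_1,\dots,h_s$ with
$$\|h_t\|_{L_1(\mu)}=1,\qquad\Big\|\int h_tx\,d\mu\Big\|>\delta .$$
This is possible because each choice is made in a subspace of codimension at most $2s-1<n$. Theorem 2.4, with $N=s$ and $K=c\,(m/s)^2$, gives the upper estimate.

Now let $\gamma\ge1/2$ and $n\le10^{-5}m$. Take $M$ from Lemma 3.2 with $\theta=(10^5n/m)^{1/2}$. Suppose that a matrix $R$ of rank less than $n$ satisfies $|M_{ij}-R_{ij}|\le1/2$ for all $i,j$. Then
$$\frac{\theta m^2}4\le\sum_{i,j}M_{ij}R_{ij}\le\|M\|_{S_4}\,n^{1/4}\|R\|_{S_2}\le(12\,\theta^2m^3n)^{1/4}\cdot\frac32\,m .$$
This implies $\theta^2m\le12\cdot6^4\,n<10^5n$, a contradiction.

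For operators into $l_\infty^m$, Gelfand numbers equal approximation numbers. Hence $c_n(M:l_1^m\to l_\infty^m)\ge1/2$. With $x_j,y_i$ from Theorem 2.3, define $Tu_j=x_j$. Then $\|T\|\le1$, and composing $T$ with the contraction $z\mapsto(\langle z,y_i\rangle)_i$ gives
$$c_n(T)\ge\frac{c_0}{2\Lambda(M)}\ge c\,\Big(\frac{\log(2m/n)}{\log(2m)}\Big)^{1-\gamma}.\qquad∎$$

## 5 Applications

### 5.1 Gelfand numbers of absolutely convex hulls

Let $A$ be a precompact subset of a space of type $p$. If $\varepsilon_n(A)\preccurlyeq n^{-\alpha}$, then $e_n(\operatorname{aco}(A))\preccurlyeq n^{-\alpha-1/p'}$. If $e_n(A)\preccurlyeq n^{-\alpha}$ with $\alpha<1/p'$, then $e_n(\operatorname{aco}(A))\preccurlyeq n^{-\alpha}$. In Hilbert space, with $p=2$, both estimates also hold for Gelfand numbers [CKP99, St00, CHR12]. In uniformly convex spaces the Gelfand numbers can behave very differently.

**Theorem 5.1.** *Let $\gamma\ge1/2$ and $\alpha>0$, and let $A$ be a precompact subset of a space of type $p$ and cotype $q$.*

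(i) *$\varepsilon_n(A)\preccurlyeq n^{-\alpha}$ implies $c_n(\operatorname{aco}(A))\preccurlyeq n^{-\alpha}(\log(n+1))^{\gamma-1}$.*

(ii) *$e_n(A)\preccurlyeq n^{-\alpha}$ implies $c_n(\operatorname{aco}(A))\preccurlyeq(\log(n+1))^{-\alpha}$.*

*In both cases the stated order is attained by a subset of $Z$.*

*Proof.* Replacing each point of $A$ by the centre of a covering ball shows that $c_{n+1}(T_A)\le\varepsilon_n(A)$. This gives (ii).

For (i), choose maps $p_j:A\to A$ with at most $2^j$ values and $\|x-p_jx\|\le C2^{-\alpha j}$. Fix $l$, and put $\pi_{2l}=p_{2l}$ and $\pi_{j-1}=p_{j-1}\pi_j$. Let $T_j:l_1(A)\to X$ map the unit vector with index $x$ to $\pi_jx$. Then $T_l$ has rank at most $2^l$, and $\|T_A-T_{2l}\|\le C2^{-2\alpha l}$. The operator $T_j-T_{j-1}$ factors through $l_1^{2^j}$ with norm at most $C2^{-\alpha(j-1)}$.

Apply Theorem 2.2 to this operator with $n=2^{2l-j}$. The additivity of the Gelfand numbers gives
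$$c_{2^{l+1}}(T_A)\preccurlyeq2^{-2\alpha l}+\sum_{j=l+1}^{2l}2^{-\alpha j}\Big(\frac{j-l}{l}\Big)^{1-\gamma}\preccurlyeq2^{-\alpha l}\,l^{\gamma-1}.$$

We turn to optimality. For large $l$, Theorem 2.2 provides sets $A_l\subset B_Z$ of at most $2^l$ points with $c_n(\operatorname{aco}(A_l))\ge c\,l^{\gamma-1}$ for $n=\lfloor10^{-5}2^l\rfloor$. The set $A=\bigcup_l2^{-\alpha l}A_l$ satisfies $\varepsilon_{2^{l+1}}(A)\le2^{-\alpha l}$, and it attains the order in (i).

Theorem 2.2 also provides such sets $A_l$ with $c_n(\operatorname{aco}(A_l))\ge c$ for $n=\lfloor2^{l/2}\rfloor$. Then $\bigcup_ll^{-\alpha}A_l$ attains the order in (ii). ∎

The estimate in (ii) holds in every Banach space. So on this scale, type $p<2$ gives no improvement at all for Gelfand numbers. In particular, the Gelfand number assertion of [CHR12, Theorem 2.3] does not extend to spaces of any type $p<2$.

### 5.2 Eigenvalues of nuclear operators and projections

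Let $\lambda_n(S)$ denote the eigenvalues of the complexification of a nuclear operator $S$, repeated according to multiplicity and ordered by non-increasing modulus. They are square summable in every Banach space, and absolutely summable in Hilbert space [P87]. Improvements under the assumption $\gamma<1/2$ go back to [KRT80].

**Theorem 5.2.**

(i) *If $X$ has type $p$ and cotype $q$, every operator $S$ on $X$ of nuclear norm at most one satisfies $|\lambda_n(S)|\le c\,n^{-1/2}\varrho(n)$. For each $n$, this order is attained by an operator on $Z$.*

(ii) *If $\gamma\ge1/2$, there is a nuclear operator on $Z$ whose eigenvalues are not $r$-summable for any $r<2$.*

(iii) *For $n\ge16$ there is a subspace $E\subset Z$ with $\dim E\le n$ such that every projection of $Z$ onto $E$ has norm at least $c\,n^{1/2}\varrho(n)$.*

*Proof.* Up to a factor $2$, we may write $S=\sum_j\mu_j\langle\cdot,y_j\rangle x_j$ with $x_j\in B_X$, $y_j\in B_{X'}$ and a probability sequence $\mu$. By the principle of related operators [P87], $S$ has the same non-zero eigenvalues as $W=(\sqrt{\mu_i\mu_j}\langle x_j,y_i\rangle)$.

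Lemma 4.1 applies to the finite sections of $W$, which converge to $W$ in Hilbert–Schmidt norm. Moreover, $j^{-1/2}\varrho(j)\le(n/j)^{3/2}n^{-1/2}\varrho(n)$ for $j\le n$. Weyl's inequality $|\lambda_n|^n\le s_1\cdots s_n$ now gives the upper estimate in (i).

For the lower estimates, take an $m\times m$ matrix $M$ as in (3.1) and put
$$\widetilde M=\begin{pmatrix}0&M\\M^{\mathsf T}&0\end{pmatrix}.$$
Then $\Lambda(\widetilde M)\le2\Lambda(M)$, and the eigenvalues of $\widetilde M$ are $\pm s_j(M)$. With the vectors and functionals that Theorem 2.3 assigns to $\widetilde M$, set
$$S_m=\frac1{2m}\sum_{j=1}^{2m}\langle\cdot,y_j\rangle x_j .$$
This operator has nuclear norm at most one. Its non-zero eigenvalues are the non-zero numbers among $\pm c_0s_j(M)/(2m\Lambda(\widetilde M))$. By (3.1), at least $\lfloor m/48\rfloor$ of them exceed $c\,m^{-1/2}\varrho(m)$. Taking $m=48n$ completes (i).

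The operators $S_m$ act on different summands of $Z$. Hence $\sum_{l\ge6}l^{-2}S_{2^l}$ is as required in (ii).

Finally, let $E$ be spanned by the eigenvectors of $S_n$ with positive eigenvalues, and let $P$ be a projection onto $E$. Then $\dim E\le n$ and
$$\|P\|\ge\operatorname{tr}(PS_n)=\operatorname{tr}(S_n|_E)=\frac{c_0\|M\|_{S_1}}{2n\,\Lambda(\widetilde M)}\ge c\,n^{1/2}\varrho(n).\qquad∎$$

Thus the exponent $1/2$ in the Kadec–Snobar theorem on projections cannot be lowered for uniformly convex spaces either.

### 5.3 Concluding remarks

(i) A space of type $p>1$ has finite cotype [MP76]. Theorem 2.1 therefore gives
$$D_n(X)\preccurlyeq n^{1/2}(\log(n+1))^{-1/p'}$$
under the sole assumption of type $p$. Letting $q\to\infty$ shows that, for $p<2$, the exponent $1/p'$ cannot be increased in this class.

(ii) The endpoints need no construction. If $p=2$ or $q=2$, then $\gamma<1/2$, and the estimate (B) is attained by $l_q$ or $l_p$. So the extremal order of $D_n(X)$ is now known for all $1<p\le2\le q<\infty$.

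(iii) Walsh matrices cannot replace the random matrices in our argument. They contain constant square submatrices of size about $\sqrt m$, so $\Lambda$ is at least a power of $m$. This agrees with Bourgain's Hausdorff–Young inequality [B82], which gives a polynomial gain for Fourier matrices in every space of non-trivial type.

(iv) For $\gamma<1/2$, both (1.2) and the upper estimate of Theorem 2.2 apply. We have not determined the exact order of the Gelfand numbers for all $n$ and $m$ in this case.

## References

[B82] J. Bourgain, A Hausdorff–Young inequality for B-convex Banach spaces. Pacific J. Math. **101** (1982), 255–262

[C85] B. Carl, Inequalities of Bernstein–Jackson type and the degree of compactness of operators in Banach spaces. Ann. Inst. Fourier **35** (1985), 79–118

[CHR12] B. Carl, A. Hinrichs, P. Rudolph, Entropy numbers of convex hulls in Banach spaces and applications. arXiv:1211.1559

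[CKP99] B. Carl, I. Kyrezi, A. Pajor, Metric entropy of convex hulls in Banach spaces. J. London Math. Soc. **60** (1999), 871–896

[CP88] B. Carl, A. Pajor, Gelfand numbers of operators with values in a Hilbert space. Invent. Math. **94** (1988), 479–504

[E72] P. Enflo, Banach spaces which can be given an equivalent uniformly convex norm. Israel J. Math. **13** (1972), 281–288

[ELP75] P. Enflo, J. Lindenstrauss, G. Pisier, On the "three space problem". Math. Scand. **36** (1975), 199–210

[FS11] J. Fox, B. Sudakov, Dependent random choice. Random Structures Algorithms **38** (2011), 68–99

[GG84] A. Garnaev, E. Gluskin, On widths of the Euclidean ball. Soviet Math. Dokl. **30** (1984), 200–204

[K81] N. J. Kalton, Convexity, type and the three space problem. Studia Math. **69** (1981), 247–287

[KP79] N. J. Kalton, N. T. Peck, Twisted sums of sequence spaces and the three space problem. Trans. Amer. Math. Soc. **255** (1979), 1–30

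[KRT80] H. König, J. R. Retherford, N. Tomczak-Jaegermann, On the eigenvalues of $(p,2)$-summing operators and constants associated with normed spaces. J. Funct. Anal. **37** (1980), 88–126

[LMS16] T. de Laat, M. Mimura, M. de la Salle, On strong property (T) and fixed point properties for Lie groups. Ann. Inst. Fourier **66** (2016), 1859–1893

[MP76] B. Maurey, G. Pisier, Séries de variables aléatoires vectorielles indépendantes et propriétés géométriques des espaces de Banach. Studia Math. **58** (1976), 45–90

[MW78] V. Milman, H. Wolfson, Minkowski spaces with extremal distance from the Euclidean space. Israel J. Math. **29** (1978), 113–131

[P87] A. Pietsch, Eigenvalues and $s$-Numbers. Cambridge Univ. Press, Cambridge, 1987

[Pi81] G. Pisier, Remarques sur un résultat non publié de B. Maurey. Séminaire d'Analyse Fonctionnelle 1980–1981, École Polytechnique, Exposé 5

[Pi82] G. Pisier, Holomorphic semigroups and the geometry of Banach spaces. Ann. of Math. **115** (1982), 375–392

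[Pi86] G. Pisier, Factorization of Linear Operators and Geometry of Banach Spaces. CBMS Regional Conf. Ser. **60**, Amer. Math. Soc., 1986

[Pi10] G. Pisier, Complex interpolation between Hilbert, Banach and operator spaces. Mem. Amer. Math. Soc. (2010); arXiv:0802.0476

[St00] I. Steinwart, Entropy of $C(K)$-valued operators. J. Approx. Theory **103** (2000), 302–328

[TJ89] N. Tomczak-Jaegermann, Banach–Mazur Distances and Finite-Dimensional Operator Ideals. Longman, Harlow, 1989
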